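# Self-similar blowup for the cubic Schrödinger equation without computer assistance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donninger and Schörkhuber proved, with computer assistance, that the focusing cubic Schrödinger equation on $\mathbb R^3$ has a smooth radial self-similar solution of finite energy. We give a short proof that uses no numerical data. It produces infinitely many such solutions, and it works for every mass-supercritical, energy-subcritical power in every dimension.

## 1. Introduction

For $\alpha>0$, the function
$$\psi_*(t,x)=\frac1{\sqrt{2\alpha}}(1-t)^{-\frac12-\frac i{2\alpha}}\,Q\Big(\frac x{\sqrt{2\alpha(1-t)}}\Big)$$
solves $i\partial_t\psi+\Delta\psi+|\psi|^2\psi=0$ on $(-\infty,1)\times\mathbb R^3$ if and only if
$$\Delta Q-Q+i\alpha(\xi\cdot\nabla Q+Q)+|Q|^2Q=0. \tag{1}$$
We write $\langle\xi\rangle=1+|\xi|$.

**Theorem 1.** *There are arbitrarily small $\alpha>0$ for which (1) has a smooth, radial, nowhere vanishing solution with*
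$$|Q(\xi)|\le C_\alpha\langle\xi\rangle^{-1},\qquad |\nabla Q(\xi)|\le C_\alpha\langle\xi\rangle^{-2}.$$
*In particular $Q\in L^4(\mathbb R^3)\cap\dot H^1(\mathbb R^3)\cap C^\infty(\mathbb R^3)$. Moreover, $|Q(\xi)|=A_0(\alpha|\xi|)(1+O(\alpha^2))$ uniformly in $\xi$, for a fixed function $A_0$ with $A_0(0)=1$.*

The same proof applies to $i\partial_t\psi+\Delta\psi+|\psi|^{2\sigma}\psi=0$ on $\mathbb R^d$.

**Theorem 2.** *Let $d\ge1$, $\sigma>0$ and $0<s:=\frac d2-\frac1\sigma<1$. There are arbitrarily small $\alpha>0$ for which*
$$\Delta Q-Q+i\alpha(\xi\cdot\nabla Q+Q/\sigma)+|Q|^{2\sigma}Q=0$$
*has a radial, nowhere vanishing solution in $L^{2\sigma+2}(\mathbb R^d)\cap\dot H^1(\mathbb R^d)\cap C^\infty(\mathbb R^d)$.*

### Previous results

The existence of one finite-energy solution of (1) is the main theorem of Donninger and Schörkhuber [DS, Theorem 1.1]. They correct a numerical approximation, using computer-verified bounds. Dahne and Figueras [DF] used validated shooting to obtain two solutions of (1), and eight profiles for $d=1$, $\sigma=2.3$. Donninger and Lichtnecker [DL] extended [DS] to nearby powers. All these proofs are computer-assisted.

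To my knowledge, proofs without a computer were previously available only for $0<s\ll1$. They are due to Kopell and Landman [KL], Rottschäfer and Kaper [RK], and Bahri, Martel and Raphaël [BMR]. Numerical work [BCR, PS] suggests that there are infinitely many profiles, and [DF, §1.1] states this as a conjecture for $0<s<1$.

### What is new

Theorem 1 contains [DS, Theorem 1.1] in full. Its proof is self-contained and uses only contraction mappings and elementary ODE theory and complex analysis. Theorem 2 proves the existence of the infinitely many profiles conjectured in [DF].

Our profiles have small $\alpha$. We do not reprove the numerical enclosure of the particular profile with $\alpha\approx0.917$ in [DS, Theorem 1.4], and we make no claim about stability.

### The idea

For small $\alpha$, equation (1) is a singular perturbation of a first-order hydrodynamic equation. The solution of that equation continues along both the real and the imaginary radial axis.

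For large complex $\omega=1/\alpha$, we construct one exact solution near each axis. Their values $b_1(\omega)$ and $b_2(\omega)$ at the origin have three properties:

1. $b_1-b_2$ is holomorphic and exponentially small in the closed first quadrant.
2. $b_2(\omega)$ is real when $\omega$ is real.
3. If $\omega$ and $b_1(\omega)$ are both real, there is a finite-energy profile.

By an argument of Landau, the first property forces $\operatorname{Im}(b_1-b_2)$ to have arbitrarily large real zeros. The other two then give the theorem. The exponentially small quantity is never computed.

The hydrodynamic description of collapse goes back to Zakharov and Kuznetsov [ZK]. Hydrodynamic profiles on the real axis were constructed by Cao-Labora, Gómez-Serrano, Shi and Staffilani [CGSS], and Lemma 4 uses similar barriers. We use the classical Madelung and Liouville transformations. Comparing solutions in different complex sectors is a standard device of exponential asymptotics.

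## 2. A lemma on zeros

The following proof is Landau's argument for Laplace transforms of positive functions; see [W, Chapter II, §5].

**Lemma 3.** *Let $g$ be holomorphic near $\{|\omega|\ge R,\ 0\le\arg\omega\le\pi/2\}$, with $|g(\omega)|\le Ce^{-a|\omega|}$ on this set for some $a>0$. Then $\operatorname{Im}g$ has arbitrarily large real zeros.*

*Proof.* Suppose not. After increasing $R$ and possibly replacing $g$ by $-g$, we have $\operatorname{Im}g>0$ on $[R,\infty)$. Let $\Gamma$ run from $R$ to $iR$ along the circle, and then up the imaginary axis. The functions
$$\Phi(t)=\int_\Gamma g(\omega)e^{t\omega}\,d\omega,\qquad \Psi(t)=\frac{\Phi(t)-\overline{\Phi(\bar t)}}{2i}$$
are holomorphic for $|\operatorname{Im}t|<a$, and are $O(e^{Rt})$ for $t\ge0$. For $-a<t<a$ we can deform $\Gamma$ to $[R,\infty)$, so
$$\Psi(t)=\int_R^\infty \operatorname{Im}g(\omega)\,e^{t\omega}\,d\omega. \tag{2}$$

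Suppose (2) holds near a real point $t_0$. Then $\Psi^{(n)}(t_0)=\int_R^\infty\omega^n\operatorname{Im}g(\omega)\,e^{t_0\omega}d\omega$. The Taylor series at $t_0$ has radius at least $a$. Summing it by monotone convergence gives (2) on $[t_0,t_0+a)$.

By induction, (2) holds for all $t\ge0$. Hence $e^{-Rt}\Psi(t)\to\infty$, a contradiction. ∎

## 3. The hydrodynamic solution

Put $\varepsilon=\alpha$, $r=\varepsilon|\xi|$ and $\Delta_r=\partial_r^2+\frac2r\partial_r$. For $A>0$ and real $v$, the function
$$Q=A(r)\exp\Big(\frac i\varepsilon\int_0^r\big(v(\tau)-\tfrac\tau2\big)\,d\tau\Big) \tag{3}$$
solves (1) if and only if
$$\varepsilon^2\frac{\Delta_rA}A+A^2-v^2+\frac{r^2}4-1=0,\qquad \partial_r(r^2A^2v)=\tfrac12r^2A^2. \tag{4}$$

First take $\varepsilon=0$ in (4). Write the solution as $v_0=rV(\zeta)$, $A_0^2=q(\zeta)$, where $\zeta=r^2$. The equations become
$$q=1-\zeta(\tfrac14-V^2),\qquad 2\zeta(qV)_\zeta+3qV=\tfrac12q. \tag{5}$$
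Eliminating $q$ gives
$$2\zeta D\,V_\zeta=P, \tag{6}$$
where
$$D=q+2\zeta V^2=1-\zeta(\tfrac14-3V^2),\qquad P=\tfrac12-3V-\zeta(\tfrac14-V^2)(\tfrac12-5V).$$

**Lemma 4.** *Equation (6) has a real-analytic solution on all of $\mathbb R$ with*
$$V(0)=\tfrac16,\qquad \tfrac1{10}<V<\tfrac12,\qquad q>0,\qquad D\asymp\langle\zeta\rangle .$$
*For $\zeta\ge0$ we have $q\asymp\langle\zeta\rangle^{-1}$ and $V=\frac12+O(\langle\zeta\rangle^{-1})$.*

*Proof.* For $W=V-\frac16$ the equation reads $2\zeta W_\zeta+3W=\zeta R(\zeta,W)$, with $R$ holomorphic near $(0,0)$. Its integral form
$$W(\zeta)=\frac\zeta2\int_0^1t^{3/2}R(t\zeta,W(t\zeta))\,dt$$
is a contraction on small holomorphic functions in a small disc. The solution is real for real $\zeta$, and $V_\zeta(0)=\frac2{135}>0$.

At $V=\frac1{10},\frac16,\frac12$, the values of $P$ are $\frac15,\ \frac{2\zeta}{27},\ -1$ respectively. Since $2\zeta V_\zeta=dV/d\log|r|$, as long as $D>0$ we have
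$$\tfrac1{10}<V<\tfrac16\quad(\zeta<0),\qquad \tfrac16<V<\tfrac12\quad(\zeta>0).$$
For $\zeta<0$ this gives $D\ge1+|\zeta|/6$ and $q\ge1$. For $\zeta>0$, the second equation in (5) is linear and homogeneous in $q$. Thus $q>0$ and $D\ge\zeta/18$. So the solution is global and $D\asymp\langle\zeta\rangle$.

As $\zeta\to+\infty$, the inequality $q>0$ gives $V=\frac12+O(\zeta^{-1})$. Therefore
$$\frac{d\log(r^3qV)}{d\log r}=\frac1{2V}=1+O(r^{-2}),$$
and $q\asymp r^{-2}$. ∎

The solution is now defined for $r$ on the cross $\mathbb R\cup i\mathbb R$. On the cross put
$$k=\sqrt{2D},\qquad \theta=\int_0^rk\,dr,\qquad \gamma=\frac\theta{rk},\qquad \mu=\frac qD,\qquad \beta=\frac\gamma{2V},\qquad \lambda=\beta\mu .$$
The map $r\mapsto\theta$ is an odd bijection of the cross, and is biholomorphic near $0$. We use $\theta$ as the independent variable and write
$$f'=\frac{df}{d\theta},\qquad \dot f=\theta f'.$$
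Then $\dot r=\gamma r$, $\gamma(0)=\mu(0)=1$ and $\lambda(0)=3$. By Lemma 4, $k\asymp\langle r\rangle$, $\langle\theta\rangle\asymp\langle r\rangle^2$ and $\gamma\asymp1$. Also
$$\mu\asymp\langle\theta\rangle^{-2}\ \text{ on }\mathbb R,\qquad \mu\asymp1\ \text{ on }i\mathbb R. \tag{7}$$

For $0<\delta<\frac1{10}$ let
$$\Omega_\delta=\{|\theta|<3\delta\}\cup\{\theta\ne0:\ \operatorname{dist}(\arg\theta,\tfrac\pi2\mathbb Z)<3\delta\}.$$
Call an even real function on the cross *tame* if it extends to a bounded holomorphic function on some $\Omega_\delta$.

If $f$ is tame, Cauchy's estimate gives $|f'|\lesssim\langle\theta\rangle^{-1}$ after decreasing $\delta$. So $\dot f$ is tame. Integrating along circular arcs shows that each value of $f$ on $\Omega_\delta$ is within $O(\delta)$ of its value at a point of the cross of the same modulus. So $1/f$ is tame if $f$ has positive infimum on the cross.

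**Lemma 5.** *The functions $V$, $\gamma$, $\beta$, $\dot k/k$, $\dot q/q$, $\dot\mu/\mu$ and $\mu$ are tame. For small $\delta$,*
$$|\mu|\gtrsim\langle\theta\rangle^{-2}\quad\text{and}\quad|\lambda|\le2\operatorname{Re}\lambda\qquad\text{on }\Omega_\delta. \tag{8}$$

*Proof.* All these functions are holomorphic near $0$. Away from $0$, put $\eta=1/\zeta$ and $E=\eta D$. Both $E$ and $\eta P$ are polynomials in $(\eta,V)$, and $\gamma^2=\theta^2\eta^2/(2E)$. Hence
$$\dot\eta=-2\gamma\eta,\qquad \dot V=\gamma\,\frac{\eta P}E,\qquad \dot\gamma=\gamma\Big(1-2\gamma-\frac{E_\eta\dot\eta+E_V\dot V}{2E}\Big).$$
This is an autonomous holomorphic system on $\{E\ne0\}$, with time $\log\theta$. Along each half-axis, outside a neighbourhood of $0$, the trajectory stays in a compact subset of $\{E\neq0\}$. Cauchy's existence theorem extends it boundedly to a half-strip of fixed width in $\log\theta$. Thus $V$ and $\gamma$ are tame, and so are their reciprocals and $\beta$.

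It follows that
$$\frac{\dot k}k=1-\gamma-\frac{\dot\gamma}\gamma,\qquad \frac{\dot q}q=\beta-3\gamma-\frac{\dot V}V,\qquad \frac{\dot\mu}\mu=\frac{\dot q}q-2\frac{\dot k}k$$
are tame. In particular $\log\mu$ extends holomorphically, with derivative $O(\langle\theta\rangle^{-1})$. It therefore changes by $O(\delta)$ along the circular arcs above. The remaining claims follow from (7) and from $\beta\asymp1$ on the cross. ∎

## 4. A normal form

For $\varepsilon\ne0$, introduce new unknowns $u,z$ by
$$A=A_0e^h,\qquad v=v_0e^{-w},\qquad w=\mu(u-z),\qquad 2h=z+w. \tag{9}$$
Let $X=(u,p,z)$, where $p=\varepsilon u'$, and let $|X|$ be the maximum norm.

**Lemma 6.** *System (4) is equivalent to*
$$\varepsilon^2\Big(u''+\frac2\theta u'\Big)+u=F(\theta,\varepsilon,X),\qquad \dot z=\lambda\,\big(u-z+G(\theta,X)\big). \tag{10}$$
*For small $\delta$, the functions $F,G$ are holomorphic for $\theta\in\Omega_\delta$, $|\varepsilon|<1$, $|X|<1$, and*
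$$|F|+|G|\le C(|\varepsilon|+|X|)^2 .$$
*They are real for real arguments and invariant under $(\theta,p)\mapsto(-\theta,-p)$.*

*Proof.* We have $r^2A^2v=r^2A_0^2v_0\,e^z$. The second equation in (4) says that the logarithmic $r$-derivative of this quantity is $1/(2v)$. Equivalently,
$$\dot z=\beta(e^w-1).$$
This is the second equation in (10), with $G=(e^w-1-w)/\mu$.

For the first equation put $\kappa=\dot k/k+2\gamma$ and $\nu=\dot q/(2q)$. These functions are tame, with $\kappa(0)=2$ and $\nu(0)=0$. Since $\Delta_r=k^2(\partial_\theta^2+\frac\kappa\theta\partial_\theta)$,
$$\frac{\Delta_rA}{k^2A}=h''+\Big(\frac2\theta+a_1\Big)h'+h'^2+a_0,$$
where
$$a_1=\frac{\kappa-2+2\nu}\theta,\qquad a_0=\frac{\dot\nu+(\kappa-1+\nu)\nu}{\theta^2}.$$
Both coefficients are holomorphic at $0$. The function $a_1$ is odd and bounded. The function $a_0$ is even and $O(\langle\theta\rangle^{-2})$, so $a_0/\mu$ is bounded by (8).

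Now use $k^2/q=2/\mu$ and $v_0^2/q=(1-\mu)/(2\mu)$. Divided by $q$, the first equation in (4) becomes
$$\frac{2\varepsilon^2}\mu\Big[h''+\Big(\frac2\theta+a_1\Big)h'+h'^2+a_0\Big]+(e^{2h}-1)+\frac{1-\mu}{2\mu}(1-e^{-2w})=0. \tag{11}$$
The last two terms equal $u+N$, where
$$N=(e^{2h}-1-2h)-\frac{1-\mu}{2\mu}(e^{-2w}-1+2w).$$
Since $w=\mu(u-z)$, both $N$ and $G$ are $O(|X|^2)$, uniformly in $\theta$.

Next, $2h'/\mu=u'+J$, where
$$J(\theta,u,z)=\frac{\mu'}\mu(u-z)+\frac{(1-\mu)\beta}\theta\cdot\frac{e^w-1}\mu .$$
This function is holomorphic, odd in $\theta$, and bounded for bounded $u,z$. After decreasing $\delta$, the functions $J_\theta$, $J_u$, $J/\theta$ and $J_z/\theta$ are therefore holomorphic and bounded too. Put $a_2=a_1+\mu'/\mu$. The first term of (11) equals
$$\varepsilon^2\Big[u''+\frac2\theta u'+\frac\mu2u'^2+B_1u'+B_0\Big],$$
with the bounded holomorphic coefficients
$$B_1=J_u+a_2+\mu J,\qquad B_0=J_\theta+\frac{2J+\beta(e^w-1)J_z}\theta+a_2J+\frac\mu2J^2+\frac{2a_0}\mu .$$
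Here $B_1$ is odd in $\theta$ and $B_0$ is even. Take $F=-N-\frac\mu2p^2-\varepsilon B_1p-\varepsilon^2B_0$. ∎

We now fix $\delta$ and write $\Omega=\Omega_\delta$. For small $|\varepsilon|$, Cauchy's estimate gives, on the ball $|X|\le|\varepsilon|$,
$$|F|+|G|\le C|\varepsilon|^2,\qquad |\partial_XF|+|\partial_XG|\le C|\varepsilon|. \tag{12}$$

On a segment $[0,\ell]\subset\Omega$, the unique bounded solution of $\dot z=\lambda(f-z)$ is
$$\mathcal Tf(\theta)=\frac1{I(\theta)}\int_0^\theta f\,dI,\qquad I(\theta)=\theta^3\exp\int_0^\theta\frac{\lambda(\tau)-3}\tau\,d\tau .$$
By (8), $|dI|\le2\,d|I|$ along the segment. Hence
$$|\mathcal Tf(\theta)|\le2\sup_{[0,\theta]}|f|. \tag{13}$$

## 5. Solutions on complex segments

Let $\omega=1/\varepsilon$ be complex, and put $c=\frac12\sin\delta$. Call $(\omega,\ell)$ *admissible* if
$$|\omega|>\omega_0,\qquad \ell\in\Omega\setminus\{0\},\qquad \delta<\arg(\omega\ell)<\pi-\delta .$$
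Here $\omega_0$ is a large constant. The constants $C$ below do not depend on $\omega$ or $\ell$.

**Lemma 7.** *For each admissible pair, (10) has a continuous solution $X_\ell$ on $[0,\ell]$ with $p_\ell(0)=0$ and $|X_\ell|\le C|\varepsilon|^2$. These solutions have the following properties.*

*(a) The function $b(\omega,\ell):=u_\ell(0)$ is holomorphic in $(\omega,\ell)$.*

*(b) It is real when $\omega>0$ and $\ell\in i(0,\infty)$.*

*(c) If $\tilde\ell=t\ell\in\Omega$ with $t>1$, then for $\theta\in[0,\ell]$,*
$$|X_{\tilde\ell}(\theta)-X_\ell(\theta)|\le C|\tilde\ell|\,|\tilde\ell-\ell|\,e^{-c|\omega|(|\ell|-|\theta|)}. \tag{14}$$

*Proof.* Identify functions on $[0,\ell]$ with radial functions on the unit ball of $\mathbb R^3$ by $\theta=\ell|y|$. Put $m=-i\omega\ell$, so that $\operatorname{Re}m\ge2c|m|$. The operator acting on $u$ in (10) becomes $1-m^{-2}\Delta_y$. Its fundamental solution is
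$$Y(y)=\frac{m^2e^{-m|y|}}{4\pi|y|},$$
and rescaling $y$ by $|m|$ shows that
$$\int_{\mathbb R^3}\Big(|Y|+\frac{|\nabla Y|}{|m|}\Big)e^{c|m||y|}\,dy\le C. \tag{15}$$

For continuous $X$ with $\sup|X|\le|\varepsilon|$, define
$$\mathcal M(X)=\big(U,\ \varepsilon U',\ \mathcal T(U+G(X))\big),\qquad U=Y*\big(1_{|y|<1}F(X)\big).$$
We use the supremum norm and the weighted norm
$$\|X\|_*=\sup_{[0,\ell]}e^{c|\omega|(|\ell|-|\theta|)}|X(\theta)|.$$
By (15), the map $F\mapsto(U,\varepsilon U')$ is bounded by $C$ in both norms. By (13), so is $\mathcal T$, because the weight decreases with $|\theta|$.

Thus (12) gives $\sup|\mathcal M(X)|\le C|\varepsilon|^2$. It also shows that $\mathcal M$ has Lipschitz constant at most $C|\varepsilon|\le\frac12$ in both norms. Let $X_\ell$ be its fixed point.

(a) In the variable $y$, the iterates $\mathcal M^n(0)$ depend holomorphically on $(\omega,\ell)$ and converge uniformly.

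(b) Here $m$ is real, and $\lambda$ is real on the segment. By the symmetries in Lemma 6, $\mathcal M$ preserves the property that $u,z$ are real and $p$ is imaginary.

(c) In the same variable $y$, the problem for $\tilde\ell$ uses the same kernel on the ball $|y|<t$. So on $[0,\ell]$,
$$X_{\tilde\ell}=\mathcal M(X_{\tilde\ell})+(\rho,\varepsilon\rho',\mathcal T\rho),\qquad \rho=Y*\big(1_{1<|y|<t}F(X_{\tilde\ell})\big).$$
In the unit ball, $\rho$ is a regular radial solution of the homogeneous equation. Hence $\rho(\theta)=\rho(0)j(\omega\theta)$, where $j(\tau)=\sin\tau/\tau$. Moreover
$$|\rho(0)|\le C|\varepsilon|^2|m|^2\,t(t-1)\,e^{-\operatorname{Re}m}=C|\tilde\ell|\,|\tilde\ell-\ell|\,e^{-\operatorname{Im}(\omega\ell)}.$$
Both $j(\tau)$ and its derivative are bounded by $e^{|\operatorname{Im}\tau|}$. Therefore $\|(\rho,\varepsilon\rho',\mathcal T\rho)\|_*\le C|\tilde\ell||\tilde\ell-\ell|$. Since $\mathcal M$ contracts $\|\cdot\|_*$, (14) follows. ∎

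## 6. Proof of Theorem 1

### Step 1. Choice of $\omega$

Set $\theta=0$ in (14) and let $t\downarrow1$. Since $b$ is holomorphic, this bounds its complex derivative:
$$|\partial_\ell b(\omega,\ell)|\le C|\ell|\,e^{-c|\omega||\ell|}. \tag{16}$$

Let $|\omega|>\omega_0$ and $-\delta<\arg\omega<\frac\pi2+\delta$. Then $(\omega,\ell)$ is admissible for every nonzero $\ell\in\Omega$ with $2\delta\le\arg\ell\le\frac\pi2-2\delta$. By (16), the limits
$$b_1(\omega)=\lim_{t\to\infty}b(\omega,te^{2i\delta}),\qquad b_2(\omega)=\lim_{t\to\infty}b(\omega,ite^{-2i\delta})$$
exist uniformly in $\omega$, so they are holomorphic.

Integrate $\partial_\ell b$ inward along the second ray to $|\ell|=\delta$, then along that circle to the first ray, and then outward. This path lies in $\Omega$, and (16) gives
$$|b_1(\omega)-b_2(\omega)|\le Ce^{-c\delta|\omega|}.$$

For real $\omega$, we may also integrate along the arc from $ite^{-2i\delta}$ to $it$. This gives $b_2(\omega)=\lim_{t\to\infty}b(\omega,it)$, which is real by Lemma 7(b).

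Lemma 3, applied to $b_1-b_2$, now shows that **$b_1(\omega)$ is real for arbitrarily large real $\omega$.** Fix such an $\omega$ and put $\alpha=\varepsilon=1/\omega$.

### Step 2. The solution near the origin

Let $\ell\to\infty$ along the ray $\arg\ell=2\delta$. Summing (14) over unit steps shows that $X_\ell$ converges locally uniformly on this ray. The limit $X$ satisfies $|X|\le C\varepsilon^2$ and the integrated form of (10):
$$u=b_1+\omega\int_0^\theta p\,d\tau,\qquad p=\frac\omega{\theta^2}\int_0^\theta\tau^2(F-u)\,d\tau,\qquad z=\mathcal T(u+G). \tag{17}$$

Consider (17) for $|\theta|\le16\varepsilon$. For given $F$, the first two equations form a linear Volterra system with kernel bounded by $\omega$. So for given $F$ and $G$, the solution is bounded by $C(|b_1|+\sup|F|+\sup|G|)$. By (12), solving (17) in this way defines a contraction on $\{\sup|X|\le\varepsilon\}$.

This applies both to continuous functions on one radius and to holomorphic functions on the disc. By uniqueness, $X$ extends holomorphically to $|\theta|<16\varepsilon$, with $|X|\le C\varepsilon^2$ there. Because $b_1$ is real, the iteration respects the symmetries in Lemma 6. Thus $u,z$ are even and
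$$X(\bar\theta)=\overline{X(\theta)}.$$

### Step 3. Continuation to the real axis

Consider the triangle $\Sigma_L=\{|\arg\theta|\le2\delta,\ \operatorname{Re}\theta\le L\}$, including its vertex $0$. Suppose that $X$ extends holomorphically to a neighbourhood of $\Sigma_L$, with
$$S:=\max_{\Sigma_L}|X|\le\varepsilon .$$
By Step 2 this holds for $L=8\varepsilon$. We claim that $S\le C\varepsilon^2$, with $C$ independent of $L$.

On the upper side of the triangle, $X$ is the solution from Step 2, by ODE uniqueness. On the lower side it is the complex conjugate. So $|X|\le C\varepsilon^2$ on these two sides, and also where $\operatorname{Re}\theta\le8\varepsilon$.

On a vertical segment $\theta=\theta_1+i\theta_2$ with $\theta_1\ge8\varepsilon$, put $u_\pm=u\pm ip$. Equation (10) gives
$$\varepsilon\,\partial_{\theta_2}u_\pm=\pm(u_\pm-f),\qquad f=F-\frac{2\varepsilon p}\theta,\qquad |f|\le C\varepsilon^2+\frac S4 .$$
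Integrate $u_+$ downward from the upper side, and $u_-$ upward from the lower side. Each equation is damped in that direction, so $|u_\pm|\le C\varepsilon^2+S/4$. Hence
$$|u|,|p|\le C\varepsilon^2+S/4\qquad\text{throughout }\Sigma_L.$$
Applying (13) along rays gives $|z|\le C\varepsilon^2+S/2$. Thus $S\le C\varepsilon^2+S/2$, which proves the claim.

In particular $S\le\varepsilon/2$ for small $\varepsilon$. Apply Cauchy's existence theorem at the points of the vertical side. It extends $X$, with $|X|\le\varepsilon$, by a distance independent of $L$. Repeating the argument, we find that $X$ extends to the whole sector $|\arg\theta|\le2\delta$ with $|X|\le C\varepsilon^2$. It is real on $[0,\infty)$.

### Step 4. The profile

Define $A>0$ and $v$ by (9), and $Q$ by (3). These functions are real-analytic, and near $r=0$ the function $A$ is even and $v$ is odd. So $Q$ is a smooth, radial, nowhere vanishing solution of (1) on $\mathbb R^3$.

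Since $h=O(\varepsilon^2)$ uniformly,
$$|Q|=A_0(r)(1+O(\varepsilon^2))\asymp\langle r\rangle^{-1}.$$
On the real axis $\mu=O(\langle r\rangle^{-4})$. Hence, as $r\to\infty$,
$$w=O(r^{-4}),\qquad \partial_rh=\tfrac12k\mu(u'+J)=O(r^{-3}),\qquad \frac{\partial_rA_0}{A_0}=\frac\nu{\gamma r}=O(r^{-1}).$$
Lemma 4 also gives $v-\frac r2=r(Ve^{-w}-\frac12)=O(r^{-1})$. Therefore
$$|\nabla Q|\le\varepsilon|\partial_rA|+A\,|v-\tfrac r2|=O(r^{-2}).$$
This proves Theorem 1. ∎

## 7. Proof of Theorem 2

We list the changes. With $\Delta_r=\partial_r^2+\frac{d-1}r\partial_r$, the substitution (3) gives
$$\varepsilon^2\frac{\Delta_rA}A+A^{2\sigma}-v^2+\frac{r^2}4-1=0,\qquad \partial_r(r^{d-1}A^2v)=s\,r^{d-1}A^2 .$$

**Section 3.** Put $q=A_0^{2\sigma}=1-\zeta(\frac14-V^2)$. The second equation in (5) becomes $2\zeta Vq_\zeta=\sigma(s-dV-2\zeta V_\zeta)q$. So (6) holds with
$$D=\sigma q+2\zeta V^2,\qquad P=\sigma(s-dV)-\zeta(\tfrac14-V^2)\big(\sigma s-(\sigma d+2)V\big).$$
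Replace $\frac1{10}$ and $\frac16$ by
$$V_\infty=\frac{\sigma s}{\sigma d+2}\qquad\text{and}\qquad V_0=\frac sd<\frac12 .$$
The local equation is $2\zeta W_\zeta+dW=\zeta R$, and $V_\zeta(0)>0$. At $V=V_\infty,V_0,\frac12$, the values of $P$ are $2V_\infty$, $2\zeta V_0(\frac14-V_0^2)$ and $-1$. The barriers therefore work as before.

For $\zeta<0$ we have $D=\sigma+|\zeta|\big(\frac\sigma4-(\sigma+2)V^2\big)$. Thus $D\asymp\langle\zeta\rangle$ provided $4(\sigma+2)V_0^2<\sigma$, that is,
$$4s^2(d+1-2s)<d^2. \tag{18}$$
The left side is strictly increasing for $0\le s\le(d+1)/3$. For $d\ge2$, its value at $s=1$ is $4(d-1)\le d^2$. For $d=1$ we have $s<\frac12$, and its value at $s=\frac12$ is $1$. So (18) holds throughout our range.

As $r\to+\infty$, we have $d\log(r^dq^{1/\sigma}V)/d\log r=s/V=2s+O(r^{-2})$. This again gives $q\asymp r^{-2}$.

Define $k,\theta,\gamma$ as before, and put $\mu=\sigma q/D$ and $\beta=s\gamma/V$. Then $\lambda(0)=d$ and $\dot q/q=\sigma(\beta-d\gamma-\dot V/V)$. The proof of Lemma 5 is otherwise unchanged.

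**Section 4.** Take
$$\kappa=\frac{\dot k}k+(d-1)\gamma,\qquad \nu=\frac{\dot q}{2\sigma q},\qquad a_1=\frac{\kappa-d+1+2\nu}\theta .$$
Replace $2/\theta$ by $(d-1)/\theta$, and replace $3$ by $d$ in the definition of $I$. Dividing the first equation by $\sigma q$ gives (11), with $(e^{2\sigma h}-1)/\sigma$ in place of $e^{2h}-1$. The linear part is the same, so Lemma 6 holds.

**Section 5.** The fundamental solution on $\mathbb R^d$ is $Y(y)=m^dY_1(m|y|)$, where
$$Y_1(\tau)=(2\pi)^{-d/2}\tau^{1-d/2}K_{d/2-1}(\tau).$$
The standard asymptotics of the modified Bessel functions at $0$ and $\infty$ give
$$|\tau|^{d-1}\big(|Y_1|+|\partial_\tau Y_1|\big)\le C\langle\tau\rangle^de^{-\operatorname{Re}\tau}\qquad(\operatorname{Re}\tau>0).$$
Hence (15) holds. The regular radial solution $j(\tau)$ is the mean of $e^{i\tau y_1}$ over the unit sphere, and obeys the same bounds as before. Lemma 7 follows, with the factor $|\tilde\ell|$ in (14) replaced by $\langle\omega\tilde\ell\rangle^d$.

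**Section 6.** Estimate (16) becomes $|\partial_\ell b|\le Ce^{-c|\omega||\ell|/2}$, which serves equally well. In (17), replace the powers $2$ by $d-1$. Replace $8\varepsilon$ and $16\varepsilon$ by $4d\varepsilon$ and $8d\varepsilon$. Step 4 then gives
$$|Q|\lesssim\langle\xi\rangle^{-1/\sigma},\qquad |\nabla Q|\lesssim\langle\xi\rangle^{-1-1/\sigma}.$$
The condition $s<1$ means $2+2/\sigma>d$, so $Q\in L^{2\sigma+2}\cap\dot H^1$. ∎
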